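\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{lem}{Lemma}
\newtheorem*{teo}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{pro}{Proposition}
\newcommand\al{\alpha}
\newcommand\la{\lambda}
\newcommand\de{\delta}
\newcommand\TT{\mathbb T}
\newcommand\DD{\mathbb D}
\newcommand\Ac{\mathcal A}
\newcommand\Ec{\mathcal E}
\newcommand\Fc{\mathcal F}
\newcommand\Mc{\mathcal M}
\newcommand\Tc{\mathcal T}
\newcommand\wh{\widehat}
\newcommand\ov{\overline}
\renewcommand\phi{\varphi}

\begin{document}

\title{Complete integrability of the classical\\ Macdonald system at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
As $q\to1$, the Macdonald operators at infinity become integrals of motion of
the periodic Benjamin--Ono equation with discrete Laplacian. We show that
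these integrals are complete, and we solve the equation for arbitrary positive
data. A spectral transform identifies the probability measures on the circle
with sequences in the unit disc, and turns the equation into independent
rotations of the terms. It gives an explicit formula for every solution. A sum
rule and an approximation argument read the Sobolev regularity of a solution
off its sequence. Consequently every solution with logarithm in $H^s$,
$s\ge1/2$, is global, bounded and almost periodic in that space.
\end{abstract}

\section*{Introduction}

The Macdonald symmetric functions \cite{M} are the stationary states of a
quantum integrable system with infinitely many degrees of freedom. Nazarov and
Sklyanin \cite{NS1} wrote its Hamiltonians in terms of Hall--Littlewood
functions, and later obtained them from a Lax operator \cite{NS2}. On the
quantum side nothing is missing: the joint spectrum is simple and explicit.

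The underlying classical system is the Benjamin--Ono equation with discrete
Laplacian, introduced by Shiraishi and Tutiya \cite{ST1,ST2,TS}. It is a
field-theoretic version of the trigonometric Ruijsenaars--Schneider model, and
it keeps the second Macdonald parameter $t$. Those works give soliton
solutions, Poisson commuting integrals and a link with the Toda hierarchy. In
\cite{TS} the degenerate case $t=0$ is solved. For $t\ne0$ we know of no
earlier result on the completeness of the integrals, or on the long-time
behaviour of general solutions. For the ordinary Benjamin--Ono equation on the
circle these questions were settled by G\'erard, Kappeler and Topalov
\cite{GK,GKT}, and an explicit solution formula was found by G\'erard \cite{G}.

Here we answer them for all $0<t<1$. Our phase space consists of all non-zero
finite positive measures on the circle. It contains both the smooth fields and
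the systems of $N$ particles for every $N$. We attach to a measure a sequence
$\al_0,\al_1,\ldots$ in the closed unit disc. Together with the total mass,
these are global coordinates. The Hamiltonians of \cite{NS1} fix precisely the
moduli $|\al_n|$, and the arguments move linearly in time. We also determine
which sequences correspond to each Sobolev class $H^s$ with $s\ge1/2$.

Several ideas come from earlier work. The rank one relation \eqref{rel} is the
one behind Ruijsenaars' action-angle map \cite{R}. For measures with finitely
many atoms our transform is a form of his map, see also \cite{FK}. The
normalisation of eigenfunctions by the shift operator follows \cite{GK}. The
$\al_n$ deform the Verblunsky coefficients, and parts (i) and (iii) of our
theorem deform Verblunsky's theorem and the strong Szeg\H o theorem in the
form given by Golinskii and Ibragimov, see \cite{Si}. The eigenvalues of our
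Lax operator are the squared singular numbers of a restriction operator on the
Hardy space. Their leading asymptotics were studied by Parfenov \cite{P}, and
we use a variational formula for them due to Fisher and Micchelli \cite{FM}.

As an application we show that the parts of a random partition with a
Macdonald measure freeze, as $q\to1$, at the values of our action variables.
For Jack functions a correspondence of this kind was developed by Moll
\cite{Mo}. We do not treat the doubly periodic equation of \cite{ST1}, nor
values of $t$ outside $(0,1)$.

Section 1 describes the classical limit and its Lax operator, and then states
the theorem and the application. Section 2 contains the proof. It first
constructs an action of an infinite torus, then solves the inverse spectral
problem and the equation, and finally passes from rational densities to
Sobolev classes.

Throughout, $0<t<1$ is fixed and symmetric functions are denoted as in
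\cite{M}, except that $M_\nu$ is the Macdonald function. We write $\DD$ for
the open unit disc, $\TT$ for its boundary, $m$ for the normalised Lebesgue
measure on $\TT$, and $\wh f_k=\int z^{-k}f\,dm$. A function $\eta\ge0$ is
identified with the measure $\eta\,dm$. The symbol $H^s$ with $s\ge1/2$ stands
for the Sobolev space on $\TT$, and $\mathcal H$ for the Hardy space of $\DD$
with the norm of $L^2(m)$.

\section{The classical system}

\subsection{Symbols of the Macdonald operators}

Let $P_\nu,Q_\nu$ be the Hall--Littlewood functions, and put
$(u;t^{-1})_k=\prod_{n<k}(1-ut^{-n})$. The main result of \cite{NS1} is that
the operator
\[
A(u)=\sum_\nu q^{-|\nu|}\,Q_\nu P_\nu^{\,*}/(u;t^{-1})_{\ell(\nu)},
\qquad
p_k^*=k\,\frac{1-q^k}{1-t^k}\,\frac{\partial}{\partial p_k},
\]
acts on $M_\nu$ with the eigenvalue
\begin{equation}\label{qeig}
a_\nu(u)=\prod_{n\ge0}\frac{t^nq^{-\nu_{n+1}}-u}{t^n-u}\,.
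\end{equation}
It is deduced in \cite[Section 2]{NS1} from the following identity in
$x_1,\ldots,x_N$ and $y_1,y_2,\ldots$, where $\Delta(x)$ is the Vandermonde
polynomial:
\begin{equation}\label{nsdet}
\Delta(x)^{-1}\det\Big[x_i^{N-j}\Big(\prod_l\frac{1-tx_iy_l}{1-x_iy_l}
-ut^{1-j}\Big)\Big]_{i,j=1}^N
=(u;t^{-1})_N\sum_\nu\frac{Q_\nu(x)P_\nu(y)}{(u;t^{-1})_{\ell(\nu)}}\,.
\end{equation}

In the limit $q\to1$ the operators $p_k$ and $p_k^*$ commute, and we replace
them by complex conjugate numbers. For a real function $\phi\in H^{1/2}$ put
\[
p_k=\frac{k\,\wh\phi_k}{1-t^k}\,,\qquad
\Ec(\phi)=\sum_{k\ge1}\frac{k\,|\wh\phi_k|^2}{1-t^k}\,,\qquad
\sigma(u)=\sum_\nu\frac{Q_\nu\,\ov{P_\nu}}{(u;t^{-1})_{\ell(\nu)}}\,.
\]
The series $\sigma(u)$ is the classical limit of $A(u)$. For $u\le0$ its terms
are non-negative and it converges, because $\sigma(0)=\exp\Ec(\phi)$ by the
Cauchy identity. The commutators $[p_k^*,p_k]$, to first order in $1-q$, give
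the symplectic form
\[
\Omega=i\sum_{k\ge1}\frac{d\wh\phi_k\wedge d\ov{\wh\phi_k}}{1-t^k}\,.
\]

We shall often use the Lebedev--Milin inequality
$\log\int e^\phi dm\le\wh\phi_0+\sum_{k\ge1}k|\wh\phi_k|^2$. It shows that
$e^{\pm\phi}$ is bounded in every $L^p$, $p<\infty$, when $\phi$ is bounded in
$H^{1/2}$. Hence weak convergence of $\phi$ in $H^{1/2}$ implies convergence
of $e^\phi$ in $L^1$.

\subsection{The equation}

Let $\Tc$ be the Fourier multiplier
$\Tc z^k=i\operatorname{sgn}(k)(1-t^{|k|})z^k$. A Hamiltonian $H$ with
variation $\de H=\int g\,\de\phi\,dm$ generates the flow
$\partial_\tau\phi=\Tc g$. Its vector field $X$ satisfies
$\iota_X\Omega=-dH$. Put $\eta=e^\phi$. When $\wh\phi_0=0$, the terms of
$\sigma(u)$ with $\ell(\nu)=1$ have numerators adding up to
$(\int\eta\,dm-1)/(1-t)$. The Hamiltonian $\int\eta\,dm$ generates
\begin{equation}\label{bo}
\partial_\tau\eta=\eta\,\Tc\eta\,.
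\end{equation}
This is the equation of \cite{ST2,TS}, with the time multiplied by $i$ so that
$\eta$ stays real.

Let $\Mc$ be the set of non-zero finite positive measures on $\TT$ with the
weak topology, and let $c_k=\int z^kd\mu$ for $\mu\in\Mc$. For $\eta\in L^2$,
equation \eqref{bo} reads
$\dot c_k=-i\sum_j\operatorname{sgn}(j)(1-t^{|j|})\,c_jc_{k-j}$. Pairing the
terms $j$ and $k-j$, we get $\dot c_0=0$ and
\begin{equation}\label{mom}
i\,\dot c_k=\sum_{0<j<k}(1-t^j)\,c_jc_{k-j}
+(1-t^k)\sum_{j\ge0}t^jc_{k+j}\,c_{-j}\qquad(k\ge1).
\end{equation}
These series converge for every measure. By a \emph{solution} we mean a
continuous curve in $\Mc$ with constant $c_0$ which satisfies \eqref{mom}.

\subsection{The Lax operator}

Fix $\mu\in\Mc$. In $L^2(\mu)$ let $U$ be multiplication by $z$, and let $v$
be the constant function $1$. For any vector $f$ write
$\Pi_f=\langle\,\cdot\,,f\rangle f$. Define
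\[
L=\sum_{k\ge0}t^k\,\Pi_{U^kv}\,,\qquad\text{that is,}\qquad
(Lf)(z)=\int\frac{f(y)}{1-tz\bar y}\,d\mu(y)\,.
\]
This is a positive operator of trace $c_0/(1-t)$, and
\begin{equation}\label{rel}
L-t\,ULU^*=\Pi_v\,.
\end{equation}
We have $L=JJ^*$, where $J:\mathcal H\to L^2(\mu)$ is given by
$(Jf)(z)=f(\sqrt t\,z)$. The closure $K$ of the range of $L$ is the closure of
the polynomials. Its dimension $N(\mu)\le\infty$ is the number of points in
the support of $\mu$. Let $\la_0\ge\la_1\ge\ldots$ be the eigenvalues of $L$
on $K$, and put $\la_n=0$ for $n\ge N(\mu)$. For $n<N(\mu)$ choose orthonormal
eigenfunctions $\psi_n$. They are holomorphic in $|z|<1/t$. Put
\[
a_n=\langle v,\psi_n\rangle,\qquad b_n=\langle U\psi_n,v\rangle .
\]

\begin{lem}
For all $n$ we have $\la_{n+1}\le t\la_n$, so the non-zero eigenvalues are
simple. For $j,n<N(\mu)$,
\begin{gather}
\label{ab}
|a_n|^2=(1-t)\la_n\prod_{l\ne n}\frac{\la_n-t\la_l}{\la_n-\la_l}\,,\qquad
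|b_n|^2=(1-t)\la_n\prod_{l\ne n}\frac{\la_n-\la_l/t}{\la_n-\la_l}\,,\\
\label{cauchy}
(\la_j-t\la_n)\,\langle U\psi_n,\psi_j\rangle=b_na_j\,.
\end{gather}
There is a unique choice of the $\psi_n$ such that $a_0>0$ and
$\langle U\psi_n,\psi_{n+1}\rangle>0$ whenever $n+1<N(\mu)$. If
$\la_{n+1}=t\la_n>0$, then for this choice $U\psi_n=\psi_{n+1}$.
\end{lem}

\begin{proof}
By \eqref{rel} the rank one perturbation $L-\Pi_v$ has the eigenvalues
$t\la_n$. So the first claim is Weyl's interlacing inequality. Likewise
$tL+\Pi_{U^*v}=U^*LU$ has the eigenvalues $\la_n$. The two perturbation
determinants are
\begin{equation}\label{pert}
1+\langle(u-L)^{-1}v,v\rangle=\prod_l\frac{u-t\la_l}{u-\la_l}\,,\qquad
1-\langle(u-tL)^{-1}U^*v,U^*v\rangle=\prod_l\frac{u-\la_l}{u-t\la_l}\,.
\end{equation}
Their residues at $u=\la_n$ and $u=t\la_n$ give \eqref{ab}. Relation
\eqref{rel} also gives $(L-t\la_n)U\psi_n=b_nv$, which implies \eqref{cauchy}.

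By \eqref{ab} we have $a_0\ne0$, and each of $b_n$ and $a_{n+1}$ vanishes
exactly when $\la_{n+1}=t\la_n$. If they do not vanish, then
$\langle U\psi_n,\psi_{n+1}\rangle\ne0$ by \eqref{cauchy}. If they do, then
$U\psi_n$ is a unit eigenvector with the eigenvalue $\la_{n+1}$. In both cases
the phase of $\psi_n$ fixes that of $\psi_{n+1}$.
\end{proof}

From now on we use this choice of the $\psi_n$. For $n<N(\mu)$ define
\[
\al_n=\frac{\ov{b_n}}{\kappa_n}\,,\qquad
\kappa_n=\bigg(\frac{(1-t)\la_n^2}{\la_n-\la_{n+1}}
\prod_{l\ne n,\,n+1}\frac{\la_n-\la_l/t}{\la_n-\la_l}\bigg)^{1/2}.
\]
All the factors in $\kappa_n$ are positive, and \eqref{ab} gives
\begin{equation}\label{gap}
1-|\al_n|^2=\frac{\la_{n+1}}{t\la_n}\,.
\end{equation}
The $\al_n$ do not change when $\mu$ is multiplied by a constant. They form
either an infinite sequence in $\DD$, or a finite sequence whose last term is
in $\TT$ and whose other terms are in $\DD$. Let $\Ac$ be the set of all such
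sequences. It is the quotient of $\ov\DD{}^{\,\infty}$ obtained by forgetting
everything after the first term of modulus one, and as such it is a compact
metrisable space.

\subsection{The main result}

For $x_1,\ldots,x_N\in\DD$ put
\[
Q(z)=\prod_{i=1}^N\frac{1-tx_iz}{1-x_iz}\,,
\]
and let $\Fc_N$ be the set of all densities $|Q|^2$. For $\phi=\log|Q|^2$ the
numbers $p_k$ of Subsection 1.1 are the power sums of the $x_i$. Thus $\Fc_N$
is a complex manifold with the coordinates $\wh\phi_1,\ldots,\wh\phi_N$, and
$\Omega$ restricts to a K\"ahler form on it.

\begin{teo}
\begin{enumerate}
\item[\rm(i)]
The map $\mu\mapsto(c_0;\al_0,\al_1,\ldots)$ is a homeomorphism
$\Mc\to(0,\infty)\times\Ac$.

\item[\rm(ii)]
Every $\mu\in\Mc$ is the initial value of a unique solution, and this solution
is global. In terms of the operators and the coordinates attached to $\mu$,
\begin{equation}\label{sol}
c_k(\tau)=\big\langle(Ue^{-i\tau(1-t)L})^kv,v\big\rangle,\qquad
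\al_n(\tau)=e^{\,i\tau(1-t)(\la_0+\ldots+\la_n)}\,\al_n\,.
\end{equation}
The solution is jointly continuous in $(\tau,\mu)$ and almost periodic in
$\tau$.

\item[\rm(iii)]
Let $s\ge1/2$. We have $\mu=e^\phi$ with $\phi\in H^s$ if and only if the
sequence $\al$ is infinite and $\sum_n(n+1)^{2s}|\al_n|^2<\infty$. In that
case
\begin{equation}\label{sum}
-\sum_{n\ge0}(n+1)\log(1-|\al_n|^2)=\Ec(\phi),\qquad
\lim_{n\to\infty}t^{-n}\la_n=\exp\wh\phi_0\,,
\end{equation}
and the logarithm $\phi(\tau)$ of the solution is a bounded, continuous and
almost periodic function of $\tau$ with values in $H^s$.

\item[\rm(iv)]
For $\phi\in H^{1/2}$ with $\wh\phi_0=0$, and for $u<0$,
\begin{equation}\label{symb}
\sigma(u)=\prod_{n\ge0}\frac{\la_n-u}{t^n-u}\,.
\end{equation}
At any smooth positive density, the Hamiltonian vector field of
$I_n=-\log(1-|\al_n|^2)$ generates the rotation $\al_n\mapsto e^{i\tau}\al_n$
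with all the other coordinates fixed. On the dense open subset of $\Fc_N$
where $\al_0\cdots\al_{N-1}\ne0$,
\[
\Omega=\sum_{n<N}dI_n\wedge d\arg\al_n\,.
\]
\end{enumerate}
\end{teo}

By (i), \eqref{gap} and \eqref{symb}, the joint level sets of the classical
Macdonald Hamiltonians are exactly the tori on which all $|\al_n|$ are fixed.
This is the completeness of these integrals.

\subsection{Macdonald measures}

A comparison of \eqref{qeig} with \eqref{symb} suggests that $\la_n$ is the
classical value of $t^nq^{-\nu_{n+1}}$. Then $I_n$ is the classical value of
$(\nu_{n+1}-\nu_{n+2})\log q^{-1}$. Here is a precise statement.

\begin{cor}
Let $x_1,\ldots,x_N\in\DD$ be distinct, and let $\la_n$ be the eigenvalues
attached to $|Q|^2$. For $0<q<1$ choose a partition $\nu$ with probability
proportional to $|M_\nu(x)|^2/\langle M_\nu,M_\nu\rangle$. Then for every $n$
we have $t^nq^{-\nu_{n+1}}\to\la_n$ in probability as $q\to1$.
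\end{cor}

\begin{proof}
Let $R=\sum_\nu M_\nu(x)M_\nu(y)/\langle M_\nu,M_\nu\rangle
=\prod_{i,j}(tx_iy_j;q)_\infty/(x_iy_j;q)_\infty$, and let $T_i$ be the shift
$x_i\mapsto qx_i$. In $N$ variables the operator $A(u)$ is
\[
A_N(u)=(u;t^{-1})_N^{-1}\,\Delta(x)^{-1}
\det\big[x_i^{N-j}(T_i^{-1}-ut^{1-j})\big],
\]
see \cite[Section 2]{NS1}. Let $u<0$, $r\in\{1,2\}$, and let $q$ be close to
$1$. The expectation of $a_\nu(u)^r$ is the value of $R^{-1}A_N(u)^rR$ at
$y=\bar x$. Conjugation by $R$ multiplies $T_i^{-1}$ on the left by
$\prod_l(1-tx_iy_l/q)/(1-x_iy_l/q)$. As $q\to1$ the shifts tend to the
identity, so by \eqref{nsdet} the expectation tends to $\sigma(u)^r$. Hence
$a_\nu(u)\to\sigma(u)$ in probability.

We have $\ell(\nu)\le N$, and $\la_n=t^n$ for $n\ge N$ by the proposition in
Subsection 2.4. Taking $N$ different values of $u$ in \eqref{qeig} and
\eqref{symb}, we see that the polynomial
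$\prod_{n<N}(u-t^nq^{-\nu_{n+1}})$ converges in probability to
$\prod_{n<N}(u-\la_n)$. So do its ordered roots.
\end{proof}

\section{Proof of the theorem}

\subsection{A torus action}

Suppose that a unitary operator $U$, a bounded operator $L$ and a vector
$v\ne0$ in some Hilbert space satisfy \eqref{rel}. Iteration gives
$L=\sum_kt^k\Pi_{U^kv}$. Identify the closed span of the $U^kv$,
$k\in\mathbb Z$, with $L^2(\mu)$, where $\mu$ is the spectral measure of the
pair $(U,v)$. Then $L$ is the Lax operator of $\mu$ on this span, and vanishes
on its orthogonal complement. So every solution of \eqref{rel} comes from a
measure.

Now start from $\mu\in\Mc$ and real numbers $\theta_n$. Let $W$ be the unitary
operator with $W\psi_n=e^{-i\theta_n}\psi_n$ which is the identity on
$K^\perp$. It commutes with $L$, so $(UW,L,v)$ again satisfies \eqref{rel}.
The spectral measure $\mu'$ of $(UW,v)$ therefore has the same $c_0$ and the
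same $\la_n$ as $\mu$. Its normalised eigenvectors are
$e^{-i(\theta_0+\ldots+\theta_{n-1})}\psi_n$. Hence
\begin{equation}\label{torus}
\al_n(\mu')=e^{\,i(\theta_0+\ldots+\theta_n)}\,\al_n(\mu).
\end{equation}
In particular the arguments of the $\al_n$ can be changed at will.

\subsection{The inverse spectral problem}

We prove (i). By homogeneity we may take $c_0=1$.

\emph{Continuity.} The operator $J^*J$ on $\mathcal H$ has the matrix entries
$t^{(j+k)/2}c_{k-j}$. So it depends continuously on $\mu$ in the operator
norm. Thus every $\la_n$ is continuous. Let $n<N(\mu)$. Near $\mu$ the simple
eigenvalue $\la_n$ has a continuous unit eigenvector $f_n$, and
$Jf_n/\sqrt{\la_n}$ is continuous in the uniform norm on $\TT$. The quantities
that fix the phases in the lemma do not vanish, so $\psi_n$ and $b_n$ are
continuous at $\mu$. So is $\kappa_n$, because $\la_l\le t^l\la_0$. This is
continuity of the map into $\Ac$.

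\emph{Injectivity.} The equality $c_0=(1-t)\sum_n\la_n$ and \eqref{gap}
determine all the $\la_n$. Then we know the $\kappa_n$, the $b_n$ and, by
\eqref{ab}, the $|a_n|$. We have $a_0>0$. If $a_{n+1}\ne0$, then
$b_na_{n+1}<0$ by \eqref{cauchy}. So we know all the $a_n$. Now \eqref{cauchy}
gives every entry $\langle U\psi_n,\psi_j\rangle$, except when
$\la_j=t\la_n$. In that case $j=n+1$ and the entry is $1$. Since $v\in K$ and
$UK\subset K$, we have determined all the moments $\langle U^kv,v\rangle$ with
$k\ge0$, and hence $\mu$.

\emph{Surjectivity.} Take a finite sequence in $\Ac$, of length $N$. Define
$\la_0,\ldots,\la_{N-1}>0$ by \eqref{gap} and $(1-t)\sum\la_n=1$. The right
hand side of the first formula in \eqref{ab} is non-negative, and it is
positive for $n=0$. Let $v\in\mathbb C^N$ have its square roots as
coordinates, and let $L=\operatorname{diag}(\la_n)$. The first equality in
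\eqref{pert} holds, because both sides have the same residues and the same
value at infinity. So $L-\Pi_v$ has the eigenvalues $t\la_n$, and equals
$tULU^*$ for some unitary $U$. Subsection 2.1 gives a measure with the
prescribed $|\al_n|$, and then one with the prescribed $\al_n$.

Finite sequences are dense in $\Ac$, and the set of probability measures is
compact. Hence our continuous injection is onto, and is a homeomorphism.

\subsection{The flows}

Let $h$ be a bounded real function of $L$. Then
\begin{equation}\label{der}
\frac{d}{d\tau}\big\langle(Ue^{-i\tau h})^kv,v\big\rangle\Big|_{\tau=0}
=-i\sum_{j=0}^{k-1}\langle U^{k-j}h\,U^jv,v\rangle .
\end{equation}
For $h=(1-t)L$ the sum on the right is
\[
(1-t)\sum_{j=0}^{k-1}\sum_{l\ge0}t^l\,c_{j-l}\,c_{k-j+l}\,.
\]
The coefficient of $c_rc_{k-r}$ here, where $r=j-l$, equals $1-t^{k-r}$ if
$0\le r<k$, and $t^{-r}(1-t^k)$ if $r<0$. So the sum is the right hand side of
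\eqref{mom}. Let $\mu(\tau)$ be the spectral measure of
$(Ue^{-i\tau(1-t)L},v)$. It has the same Lax operator $L$, so the same
computation applies at every $\tau$. Thus $\mu(\tau)$ is a global solution,
and \eqref{torus} gives \eqref{sol}. Joint continuity follows from (i). The
solution is the image of a linear flow on a compact torus under a continuous
map, so it is almost periodic.

For uniqueness let $d_k$ be the differences of the moments of two solutions
with the same mass. Since $|c_j|\le c_0$, equation \eqref{mom} gives
\[
|\dot d_k|\le2c_0\sum_{0<j<k}|d_j|+c_0\sum_{j\ge0}t^j(|d_{k+j}|+|d_j|).
\]
Fix $\beta\in(t,1)$. Then $\sum_k\beta^k|\dot d_k|\le C\sum_k\beta^k|d_k|$,
and Gronwall's inequality completes the proof of (ii).

Next let $\eta$ be smooth and positive, and write $\la=\la_n$,
$\psi=\psi_n$. First order perturbation theory for $J^*J$ gives
$\de\log\la=\int g\,\de\phi\,dm$ with $g=|\psi|^2\eta$. Write
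$\chi=\eta\psi=\chi_++\chi_-$, where $\chi_+$ contains the non-negative
frequencies and $\chi_-$ the negative ones. The eigenvalue equation says that
$t^j\wh\chi_j=\la\wh\psi_j$ for $j\ge0$. For $k>0$ we obtain
\[
\wh g_k=(\wh{\bar\psi\chi})_k
=\la\sum_{j\ge0}t^{-j-k}\,\ov{\wh\psi_j}\,\wh\psi_{j+k}\,,\qquad
(\wh{\psi\bar\chi_+})_k
=\la\sum_{j\ge0}t^{-j}\,\ov{\wh\psi_j}\,\wh\psi_{j+k}=t^k\,\wh g_k\,.
\]
Since also $g=\psi\bar\chi$, the function $\psi\bar\chi_-$ has the Fourier
coefficients $(1-t^k)\wh g_k$ for $k>0$. It has no others. Therefore
\[
\Tc g=i(\psi\bar\chi_--\bar\psi\chi_-),\qquad
\eta\,\Tc g=i(\chi_+\bar\chi_--\bar\chi_+\chi_-),
\]
and for $k\ge0$
\[
\int z^k\,\eta\,\Tc g\,dm
=-i\sum_{j=0}^{k-1}\ov{\wh\chi_j}\,\wh\chi_{j-k}
=-i\sum_{j=0}^{k-1}\langle U^jv,\psi\rangle\langle U^{k-j}\psi,v\rangle .
\]
This is \eqref{der} with $h=\Pi_\psi$. So $\log\la_n$ generates the circle
action with $\theta_n=\tau$ and all other $\theta_l=0$. By \eqref{gap} we have
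$I_n=\log\la_n-\log\la_{n+1}+\log t$. By \eqref{torus} it generates the
rotation of $\al_n$ alone, as claimed in (iv).

\subsection{Rational densities}

\begin{pro}
The set $\Fc_N$ consists exactly of the measures with $\la_n=t^n$ for all
$n\ge N$. For $|Q|^2\in\Fc_N$ the left hand side of \eqref{nsdet} at
$y=\bar x$ equals $\prod_{n<N}t^{-n}(\la_n-u)$.
\end{pro}

\begin{proof}
Let $\eta=|Q|^2$ and put
\[
E(z)=\prod_i(1-x_iz),\qquad D(z)=\prod_i(z-\bar x_i),\qquad
D_t(z)=\prod_i(z-t\bar x_i).
\]
On $\TT$ we have $\eta=E(tz)D_t(z)/(E(z)D(z))$. The polynomials $E$ and $D$
are coprime. So for any polynomial $p$ we can write $pD_t=rD+r'E$ with
$\deg r'<N$. For $f=p(z)/E(tz)$ this gives $\eta f=r/E+r'/D$. The first term
is holomorphic in $\ov\DD$, and the second has only negative frequencies.
Hence
\[
Lf=r(tz)/E(tz).
\]
If $p=z^kD$, then $r=z^kD_t$ and $Lf=t^{N+k}f$. If $\deg p<N$, then
$\deg r<N$, so these functions $f$ form an invariant subspace $V$ of dimension
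$N$. The two families are linearly independent and span a dense subspace of
$K$. By the lemma no eigenvalue on $V$ can lie in $(0,t^N]$. So $\la_n=t^n$
for $n\ge N$, and the eigenvalues on $V$ are $\la_0,\ldots,\la_{N-1}$.

By continuity we may assume that the $x_i$ are distinct and non-zero. For
$\deg p<N$ the polynomial $r$ is determined by its values
\[
r(1/x_i)=p(1/x_i)\prod_l\frac{1-tx_i\bar x_l}{1-x_i\bar x_l}\,.
\]
The equation $Lf=uf$ means $r(z)=u\,p(z/t)$. At the points $1/x_i$ it is a
linear system for the coefficients of $p$. After the $i$th equation is
multiplied by $x_i^{N-1}$, its matrix is the one in \eqref{nsdet} with
$y=\bar x$. So the left hand side of \eqref{nsdet} vanishes at
$u=\la_0,\ldots,\la_{N-1}$. It is a polynomial of degree $N$ in $u$ with the
leading coefficient $\prod_{n<N}(-t^{-n})$. This proves the second claim.

Conversely, suppose that $\la_n=t^n$ for $n\ge N$, and put $\psi=\psi_N$. By
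the lemma $z^k\psi=\psi_{N+k}$ for all $k\ge0$. These functions are
orthonormal, so $|\psi|^2\mu=m$. As $\psi$ is holomorphic near $\TT$ and $\mu$
is finite, $\psi$ has no zeros on $\TT$, and $\mu$ has the density
$\eta=|\psi|^{-2}$. Put $\chi=\eta\psi=1/\bar\psi$. The eigenvalue equations
for $z^k\psi$ say that $(z^k\chi)_+=t^Nz^k\psi(z/t)$ for all $k\ge0$. Hence
$\chi_-=0$ and $\chi=t^N\psi(z/t)$. In other words,
\[
t^N\,\psi(z/t)\,\ov{\psi(1/\bar z)}=1 .
\]
The factor $\psi(z/t)$ is holomorphic in $\DD$, and the last factor is
holomorphic for $t<|z|\le\infty$. So $\psi$ is rational, and it has no poles
in $|z|\le1/t$. The identity matches each zero $\bar x$ of $\psi$ on the
Riemann sphere with a pole $1/(tx)$ of the same order. Therefore
\[
\psi=C\prod_{i=1}^{N'}\frac{z-\bar x_i}{1-tx_iz}\,,\qquad x_i\in\DD\,,
\]
and $\eta=|C|^{-2}|Q|^2$. The first part of the proof shows that
$t^{-n}\la_n\to|C|^{-2}$ and that $\psi$ has the eigenvalue $|C|^{-2}t^{N'}$.
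Thus $|C|=1$ and $N'=N$.
\end{proof}

Together with \eqref{nsdet}, the proposition proves \eqref{symb} on $\Fc_N$.
Denote the left hand side of the first equality in \eqref{sum} by $S(\mu)$,
and put $S(\mu)=\infty$ if the sequence $\al$ is finite. On $\Fc_N$, the
equality \eqref{gap} and the proposition at $u=0$ give
\begin{equation}\label{fin}
S=\sum_{n<N}\log(t^{-n}\la_n)
=\log\prod_{i,l}\frac{1-tx_i\bar x_l}{1-x_i\bar x_l}=\Ec(\phi).
\end{equation}

Let us compute $\Omega$ on $\Fc_N$. By the proposition and (i), the map
$(\al_0,\ldots,\al_{N-1})$ is a homeomorphism $\Fc_N\to\DD^N$, and it is
smooth because the eigenvalues are simple. For $n<N$ the rotation of $\al_n$
preserves $\Fc_N$. Along its orbits $J^*J$ is smooth in $\tau$, hence so is
the density $|\psi_N|^{-2}$. Thus its generator $X_n$ is tangent to $\Fc_N$,
and $\iota_{X_n}\Omega=-dI_n$ by Subsection 2.3.

Where $\al_0\cdots\al_{N-1}\ne0$ the fields $X_n$ are independent. As $\Omega$
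is non-degenerate, the $I_n$ and $\arg\al_n$ are local coordinates there. The
closed form $\Omega-\sum dI_n\wedge d\arg\al_n$ is annihilated by every $X_n$.
So it involves only the $dI_n$, with coefficients that depend only on the
$I_n$. It suffices to check that it vanishes on the locus where all
$\al_n>0$. The reflection $z\mapsto\bar z$ conjugates the $\al_n$. By (i) the
measures in that locus are therefore symmetric, and their $\wh\phi_k$ are
real. So both forms restrict to zero there, as required.

\subsection{The sum rule}

For a real function $\phi\in H^{1/2}$ with $\wh\phi_0=0$ put
\[
F(z)=\exp\Big(-\sum_{k\ge1}\frac{\wh\phi_k\,z^k}{1-t^k}\Big),
\qquad\text{so that}\qquad e^\phi=|F(tz)/F(z)|^2\ \text{ on }\TT .
\]
If $\phi$ is a trigonometric polynomial, then $F$ is entire and has no zeros,
and we can approximate it by its Taylor polynomials. It follows that the
logarithms of the densities from $\bigcup_N\Fc_N$ are dense among all these
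$\phi$, in the norm of $H^{1/2}$.

By (i) and Fatou's lemma, $S$ is lower semicontinuous on $\Mc$. Hence
\eqref{fin} implies $S(e^\phi)\le\Ec(\phi)$ for every $\phi\in H^{1/2}$.

Conversely, let $S(\mu)<\infty$. By \eqref{gap} the sequence $t^{-n}\la_n$
decreases to a positive limit. Multiplying $\mu$ by a constant, we make this
limit $1$. Let $\mu_N=e^{\phi_N}\in\Fc_N$ have the coordinates
$\al_0,\ldots,\al_{N-1},0,0,\ldots$ The eigenvalues of $\mu_N$ increase to
those of $\mu$. So the masses converge, and $\mu_N\to\mu$ by (i). By
\eqref{fin} we have $\Ec(\phi_N)=S(\mu_N)\le S(\mu)$. A subsequence of the
$\phi_N$ therefore converges weakly in $H^{1/2}$ to some $\phi$. Then
$\mu=e^\phi$, $\wh\phi_0=0$ and $\Ec(\phi)\le S(\mu)$. This proves \eqref{sum}
and the criterion in (iii) for $s=1/2$.

On a torus with fixed $c_0$ and fixed $|\al_n|$, both $\wh\phi_0$ and
$\Ec(\phi)$ are constant by \eqref{sum}. So weak convergence of measures on
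this torus gives weak convergence of $\phi$ in $H^{1/2}$ together with
convergence of an equivalent Hilbert norm. Hence $\phi$ is a continuous map
from the torus to $H^{1/2}$. By \eqref{sol} this completes (iii) for $s=1/2$.

Both sides of \eqref{symb} are continuous in $\phi\in H^{1/2}$. For the right
hand side this follows from $\la_n\le t^n\la_0$. On the left, the non-negative
terms $Q_\nu\ov{P_\nu}$ and their sum $\exp\Ec(\phi)$ are all continuous. So
the sequence of these terms is continuous in $\ell^1$, while
$0<1/(u;t^{-1})_{\ell(\nu)}\le1$. Thus \eqref{symb} extends from the sets
$\Fc_N$ by density, and (iv) is proved.

\subsection{Finishing the proof}

It remains to prove (iii) for $s>1/2$. Under either of its two conditions we
already know that $\mu=e^\phi$ with $\phi\in H^{1/2}$. We may assume that
$\wh\phi_0=0$. Then $F$ and $1/F$ lie in the Hardy class of every finite
exponent, with norms bounded in terms of $S(\mu)$. Put
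\[
\de_N=\log(t^{-N}\la_N)=\sum_{n\ge N}I_n\,.
\]
The series $\sum(n+1)^{2s}|\al_n|^2$ converges if and only if
$\sum(N+1)^{2s-1}\de_N$ does. Let $F_N$ be the Taylor polynomial of $F$ of
order $N$. Then $F\in H^s$ if and only if
$\sum(N+1)^{2s-1}\|F-F_N\|_2^2<\infty$. We shall compare $\de_N$ with
$\|F-F_N\|_2^2$.

Let $B$ be a Blaschke product with the zeros $\zeta_1,\ldots,\zeta_d\in\DD$.
Put
\[
E(z)=\prod_{i=1}^d\big(1-\bar\zeta_iz/\sqrt t\,\big),\qquad
\rho=E/F,\qquad\Theta(z)=\rho(z)/\rho(tz).
\]
The polynomial $E(tz)$ has no zeros in $\ov\DD$. So $\Theta\in\mathcal H$ and
$\Theta(0)=1$, whence $\|\Theta\|_2^2=1+\|\Theta-1\|_2^2$. On $\TT$ we have
\begin{equation}\label{bla}
|B(\sqrt t\,z)|^2\,e^{\phi(z)}=t^d\,|\Theta(z)|^2 .
\end{equation}

\emph{Suppose that $\phi\in H^s$.} Then $F$ and $1/F$ belong to the algebra
$H^s$, and $F_N\to F$ uniformly in $\ov\DD$. For large $N$ the polynomial
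$F_N$ has no zeros in $\ov\DD$, so we can take $E=F_N$ and $d=N$, allowing
some $\zeta_i=0$. Let $\la_n'$ be the eigenvalues attached to the density
$|\Theta|^2$. The subspace $B\mathcal H$ has codimension $N$. By the min-max
principle and \eqref{bla}, $\la_N\le t^N\la_0'$. The function $\log|\Theta|^2$
lies in $H^s$ and has mean zero, so $\la_n'\ge t^n$ by \eqref{sum}. The
formula for the trace now gives
\[
e^{\de_N}-1\le\la_0'-1\le\sum_{n\ge0}(\la_n'-t^n)
=\frac{\|\Theta-1\|_2^2}{1-t}\le C\,\|F-F_N\|_2^2\,.
\]
In the last step we used that $\rho\to1$ uniformly. Hence
$\sum(n+1)^{2s}|\al_n|^2<\infty$.

\emph{Suppose that $\sum(n+1)^{2s}|\al_n|^2<\infty$.} Below, the constants
depend only on $t$, $s$ and the moduli $|\al_n|$. The theorem of Fisher and
Micchelli \cite{FM} concerns a positive measure with compact support in $\DD$.
It says that the $N$th Kolmogorov width of the unit ball of $\mathcal H$ in
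$L^2$ of that measure is the infimum, over the Blaschke products $B$ of degree
at most $N$, of the norm of the map $g\mapsto Bg$ from $\mathcal H$ to that
$L^2$. For us it reads
\[
\la_N=\inf_{\deg B\le N}\ \sup_{\|g\|_2\le1}\|J(Bg)\|^2 .
\]
These products form a compact family under locally uniform convergence, so the
infimum is attained. Take a minimising $B$ and take $g=1$. By \eqref{bla} we
get $\|\Theta-1\|_2^2\le e^{\de_N}-1\le C\de_N$. Further,
\[
\rho(z)=\prod_{k\ge0}\Theta(t^kz),\qquad
|\Theta(t^kz)-1|\le\frac{t^k\,\|\Theta-1\|_2}{\sqrt{1-t^2}}
\quad(k\ge1,\ |z|\le1).
\]
So for every $N$ there is a polynomial $E_N$ of degree at most $N$ with
\begin{equation}\label{app}
\|E_N/F-1\|_2\le C\,\de_N^{1/2}.
\end{equation}

Our assumption implies $\de_N\le CN^{-2s}$. Choose $r\in(1,2)$ with $1/r<s$.
By \eqref{app} and H\"older's inequality, $\|E_N-F\|_r\le CN^{-s}$. Nikolskii's
inequality for polynomials then gives
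$\|E_{2N}-E_N\|_\infty\le CN^{1/r-s}$. Summing over the powers of $2$, we find
that $\|F\|_\infty\le C$. Now \eqref{app} yields
\[
\|F-F_N\|_2^2\le\|F-E_N\|_2^2\le C\de_N\,.
\]
Thus $F\in H^s$. Moreover this bound on the Fourier tails is uniform on the
torus with fixed $|\al_n|$. So the functions $F$ attached to the points of
that torus form a precompact subset of $H^s$.

In particular they are uniformly H\"older continuous. Since $1/F$ is uniformly
bounded in every $L^p$, it follows that $|F|\ge1/C$ on $\TT$. Therefore the
functions $\phi=\log|F(tz)|^2-\log|F(z)|^2$ lie in $H^s$, and form a
precompact subset of it. We already know that $\phi$ is a continuous map from
the torus to $H^{1/2}$. By precompactness it is continuous into $H^s$. By
\eqref{sol} the solution is the image of a linear flow under this map. It is
therefore bounded, continuous and almost periodic in $H^s$. The theorem is
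proved. \qed

\end{document}
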